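\documentclass[reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{teor}{Theorem}[section]
\newtheorem{lema}[teor]{Lemma}
\newtheorem{prop}[teor]{Proposition}
\newtheorem{coro}[teor]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[teor]{Definition}
\newtheorem{nota}[teor]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\w}{\omega}
\newcommand{\br}{\mathbf{r}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\n}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\DeclareMathOperator{\Sch}{Sch}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Simple Lyapunov spectrum for stochastic Navier--Stokes equations]
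{Simplicity of the Lyapunov spectrum for the two-dimensional stochastic Navier--Stokes equations and their passive scalars}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 37H15, 37L55, 35Q30, Secondary: 60H15, 76F25}
\begin{abstract}
The Navier--Stokes equations on the two-dimensional torus are considered with a white-in-time force which acts on all Fourier modes with a power-law spectrum. They drive two linear skew-product semiflows: their own linearization, and the advection and diffusion of a passive scalar. For both, and for every positive viscosity and diffusivity, all the Lyapunov exponents are shown to be finite and simple. Thus there is an exponential separation of every order, although no invariant cone is used. It follows that the projective process and all the Grassmannian processes have a unique stationary measure. In particular, every normalized passive scalar converges exponentially, up to sign, to a single stationary random pattern, the strange eigenmode.
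\end{abstract}
\keywords{Random dynamical systems, Oseledets decomposition, generalized exponential separation, stochastic Navier--Stokes equations, projective process, strange eigenmode}
\maketitle

\section{Introduction}\label{sec-intro}
The subject of this paper is the Lyapunov spectrum of the randomly forced Navier--Stokes equations on the two-dimensional torus. A stationary solution drives two linear parabolic equations: the linearized Navier--Stokes equation, and the advection-diffusion equation for a scalar of mean zero. Each has Lyapunov exponents $\lambda_1\ge\lambda_2\ge\cdots$ in $[-\infty,\infty)$, repeated according to multiplicity. When the force is white in time and has a nondegenerate power-law spectrum, we prove that
\[
\lambda_1>\lambda_2>\lambda_3>\cdots,\qquad \lambda_k>-\infty\ \text{ for every }k.
\]
There is no restriction on the size of the viscosity, the diffusivity or the force.
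\par\smallskip
The existence of these exponents goes back to Ruelle~\cite{Rue}. Upper bounds for their sums are classical, see Constantin and Foias~\cite{CoFo}, and their independence of the Sobolev norm was studied by Blumenthal and Punshon-Smith~\cite{BlPS}. For scalars, the inequality $\lambda_1>\lambda_2$ expresses a numerical observation of Pierrehumbert~\cite{Pi}: a stirred tracer settles into a decaying pattern, the \emph{strange eigenmode}, whose shape is selected by the flow. Liu and Haller~\cite{LiHa} studied such patterns by means of inertial manifolds, under a spectral gap condition.
\par\smallskip
Lower bounds are more delicate, since some bounded velocity fields produce superexponential decay (Rowan~\cite{Ro}). For linear equations with multiplicative white noise, Hairer and Rosati~\cite{HaRo} showed that the noise drives the normalized solution, or \emph{projective process}, away from high frequencies. The closest work to ours is that of Hairer et al.~\cite{HPRY}. For the two equations considered here, it establishes a drift condition for the projective process and a lower bound for $\lambda_1$ by a negative power of the diffusion parameter. To our knowledge, the finiteness of the remaining exponents, the simplicity of any of them, and the uniqueness of the stationary measure of the projective process have remained open. We settle these three questions.
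\par\smallskip
For products of random matrices, simplicity follows from the criteria of Guivarc'h and Raugi~\cite{GuRa} and Gol'dsheid and Margulis~\cite{GoMa}. In infinite dimension, a gap below $\lambda_1$, known as \emph{generalized exponential separation}, is usually obtained from a cone and a focusing condition, as in Mierczy\'nski and Shen~\cite{MiSh}. Our starting point is the approach of Kryspin et al.~\cite[Section~3]{KMNO}. They take the Oseledets decomposition first, which leaves only a finite-dimensional space to be examined. If its dimension is $l$ and its exponent is $\lambda$, its volume grows at the exact rate $l\lambda$, and they show that for $l\ge2$ this is incompatible with focusing. We follow this plan for every Oseledets space. Focusing is replaced by the fact that the finite-dimensional compressions of the solution operators satisfy no polynomial identity.
\par\smallskip
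Section~\ref{sec-prel} contains the setting and the known results that we use. Section~\ref{sec-finite} shows that all the exponents are finite (Theorem~\ref{thm-finite}). The physical mechanism is that of~\cite{HaRo,HPRY}, but the proof is different. If a volume is very small at a late time, then so are its derivatives with respect to the noise, and these derivatives control the volume at an early time. The resulting H\"older inequality has an exponent which does not depend on the late time.
\par\smallskip
Section~\ref{sec-focus} provides the substitute for focusing. Its algebraic part uses a diagonal operator to isolate elementary matrices in a Lie algebra, a device employed by Bedrossian and Punshon-Smith~\cite{BePS} for Galerkin truncations of the Navier--Stokes equations. Its probabilistic part uses the strong Feller property to pass from almost sure identities to controlled paths, as in Bedrossian et al.~\cite{BBPS}.
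\par\smallskip
Section~\ref{sec-simple} proves the main result, Theorem~\ref{thm-main}. The volume growth enters through the invariance principle of Ledrappier~\cite{Le}, which is applied in both directions of time, as in Bonatti et al.~\cite{BGV} and Avila and Viana~\cite{AvVi}. Finally, Section~\ref{sec-conseq} deduces the uniqueness of the stationary measures (Theorem~\ref{thm-grass}) and the convergence to the strange eigenmode (Corollary~\ref{cor-strange}).

\section{Linear semiflows driven by the stochastic Navier--Stokes equations}\label{sec-prel}
Let $\T^2=(\R/2\pi\Z)^2$ carry the normalized Lebesgue measure. We denote by $H^r$ the Sobolev space of real functions of mean zero, with norm $\n{f}_r=\n{(-\Delta)^{r/2}f}_{L_2}$, and we write $H=H^0$ and $\n{\cdot}=\n{\cdot}_0$. For $j\in\Z^2_*=\Z^2\setminus\{0\}$ put $e_j(x)=e^{\mathrm{i}j\cdot x}$. Further,
\[
\{f,g\}=\partial_1f\,\partial_2g-\partial_2f\,\partial_1g,\qquad a\times j=a_1j_2-a_2j_1,\qquad j^\perp=(-j_2,j_1).
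\]

\subsection{The driving process}
The vorticity $w$ satisfies
\begin{equation}\label{eq-NS}
dw=\bigl(\nu\Delta w-\{\Delta^{-1}w,w\}\bigr)\,dt+Q\,dW,
\end{equation}
where $\nu>0$ and $W$ is a cylindrical Wiener process on $H$. The velocity is $u=\nabla^\perp\Delta^{-1}w$. The following assumption is in force in the whole paper.
\begin{enumerate}[label=(\textbf{A}),leftmargin=30pt]
\item\label{A} (Nondegeneracy) $Qe_j=q_je_j$, where $q_j=q_{-j}$ and $c\,|j|^{-\alpha}\le q_j\le C\,|j|^{-\alpha}$ for all $j\in\Z^2_*$, with constants $c,C>0$ and $\alpha\ge10$.
\end{enumerate}
Put $\cX=H^{\alpha-3/2}$. The next three properties are known. For \ref{N1} and \ref{N3} see Kuksin and Shirikyan~\cite[Chapter~2]{KuSh}; for \ref{N2} see Flandoli and Maslowski~\cite{FlMa}, Ferrario~\cite{Fe} and, in the present scale of spaces, \cite{BBPS}.
\begin{enumerate}[label=(\textbf{N\arabic*}),leftmargin=30pt]
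\item\label{N1} (Well-posedness) For each $w_0\in\cX$ there is a unique solution with continuous paths in $\cX$. On $[0,T]$ it is a continuous function of $(w_0,QW)\in\cX\times C([0,T],H^{\alpha-5/4})$, and it depends smoothly on an additional force in $L_2([0,T],H^\alpha)$. The solutions form a Markov process, with laws $\PP_{w_0}$.
\item\label{N2} (Strong Feller property) The map $w_0\mapsto\PP_{w_0}(w_t\in K)$ is continuous for every $t>0$ and every Borel set $K\subset\cX$. There is a unique stationary measure $\mu$, and the stationary process is mixing.
\item\label{N3} (Moments) For the stationary process and every $T>0$, all the moments of $\sup_{0\le t\le T}\n{w_t}_8$ are finite, and $\EE\exp\bigl(\eta\int_0^T\n{w_t}_1^2\,dt\bigr)<\infty$ for some $\eta>0$.
\end{enumerate}
We note two consequences. The unforced solution is smooth for $t>0$, any smooth path solves~\eqref{eq-NS} for a suitable force, and $QW$ has full support among the paths vanishing at $0$. Hence, by~\ref{N1},
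\begin{equation}\label{eq-support}
\text{on $[0,T]$, the support of $\PP_{w_0}$ contains all continuous paths from $w_0$.}
\end{equation}
In particular $\mu$ has full support. If $\mu(K)=0$, the continuous function in~\ref{N2} vanishes $\mu$-a.e., and so everywhere. Therefore
\begin{equation}\label{eq-ac}
\PP_{w_0}(w_t\in\cdot\,)\ll\mu\quad\text{ for all } w_0\in\cX\text{ and }t>0.
\end{equation}
Let $\Omega=C(\R,\cX)$, let $\PP$ be the law of the two-sided stationary process, and let $\theta_t$ be the shift. The map $\theta_1$ is ergodic. The \emph{past} and the \emph{future} of $\w\in\Omega$ are its restrictions to $(-\infty,0]$ and $[0,\infty)$.

\subsection{The linear equations}
Fix $\kappa>0$ and $\chi\in\{0,1\}$, and consider
\begin{equation}\label{eq-linear}
\partial_t\rho=\kappa\Delta\rho+L_{w_t}\rho,\qquad L_v\rho:=-\{\Delta^{-1}v,\rho\}-\chi\,\{\Delta^{-1}\rho,v\}.
\end{equation}
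For $\chi=0$ this is the passive scalar equation. For $\chi=1$ and $\kappa=\nu$ it is the linearization of~\eqref{eq-NS}; we write $L^1_v$ for $L_v$ when $\chi=1$. In Fourier variables,
\begin{equation}\label{eq-fourier}
L_{e_a}e_j=c(a,j)\,e_{j+a},\qquad c(a,j):=-(a\times j)\bigl(|a|^{-2}-\chi\,|j|^{-2}\bigr).
\end{equation}
The usual product estimates and duality give, for the integers $-2\le r\le6$,
\begin{equation}\label{eq-product}
\n{L_v\rho}_r+\n{L_v^*\rho}_r\le C\,\n{v}_{\max\{r+1,3\}}\,\n{\rho}_{r+1}.
\end{equation}
Let $U(t,t')$ be the solution operator of~\eqref{eq-linear} from time $t$ to time $t'\ge t$. The operators $U_\w(t)=U(0,t)$ define a linear skew-product semiflow on $H$ covering $(\theta_t)$. By Duhamel's formula, if a sequence of paths is uniformly bounded in $\cX$ and converges at almost every time, then the operators $U(0,t)$ converge in norm.
\par\smallskip
On the exterior power $\bigwedge^kH$, the norm of $\rho^1\wedge\dots\wedge\rho^k$ is the volume spanned by these vectors. There $U$ acts on all the factors and $L_v$ acts by the Leibniz rule. Let $\Gr_k$ be the set of $k$-dimensional subspaces of $H$, where $\dist$ is the norm distance between orthogonal projections. For $V\in\Gr_k$ with orthonormal basis $g^1,\dots,g^k$ put
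\[
\Lambda(V):=\n{g^1}_1^2+\dots+\n{g^k}_1^2\in[1,\infty],
\]
and set $\Lambda(\{0\}):=1$. By Rellich's theorem, the orthonormal frames on which $\Lambda$ is bounded by a given constant form a compact set.
\par\smallskip
When $w$ is stationary and $T$ is fixed, the letter $X$ denotes a random variable $X\ge1$ whose moments of all orders are bounded in terms of $T$, $k$ and the parameters of the equations. Like the constants $C$, it may change from line to line.

\begin{lema}\label{lm-apriori}
Let $w$ be stationary. The following assertions hold simultaneously for all $0\le t<t'\le T$.
\begin{itemize}
\item[\rm(i)] For the integers $-1\le r\le r'\le6$,
\[
\n{U(t,t')\rho}_{r'}+\n{U(t,t')^*\rho}_{r'}\le X\,(t'-t)^{(r-r')/2}\,\n{\rho}_r.
\]
\item[\rm(ii)] The operator $U(t,t')$ is compact and injective, and its range is dense. This holds for every continuous path in $\cX$.
\item[\rm(iii)] If $\br_t\neq0$ is the exterior product of $k$ solutions and $V_t$ is their span, then
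\[
\Lambda(V_{t'})\le X\Lambda(V_t),\qquad\Bigl|\frac{d}{dt'}\ln\n{\br_{t'}}+\kappa\,\Lambda(V_{t'})\Bigr|\le X.
\]
\item[\rm(iv)] $\n{w_{t'}-w_t}_6\le X\,(t'-t)^{1/3}$.
\end{itemize}
\end{lema}
\begin{proof}
Ladyzhenskaya's inequality gives $|\ip{\rho}{L_w\rho}|\le C\n{w}_1\n{\rho}^{3/2}\n{\rho}_1^{1/2}$. Therefore $\n{U(t,t')}\le\exp\bigl(C\int_0^T\n{w}_1^{4/3}\bigr)$, which has all moments by~\ref{N3}. On intervals shorter than $c\,(1+\sup\n{w}_8)^{-2}$, Duhamel's formula and~\eqref{eq-product} give (i) with a deterministic constant. On a longer interval we use this near both ends and the bound in $H$ in between. This proves (i) and the compactness.
\par\smallskip
For (iii) we use the Dirichlet quotient argument of Bardos and Tartar~\cite{BaTa}. As an antisymmetric function on $(\T^2)^k$, $\br$ satisfies $\partial_t\br=\kappa\Delta\br-\mathbf u\cdot\nabla\br+B\br$, where $\mathbf u=(u(x^1),\dots,u(x^k))$ and $\n{B}\le C\n{w}_3$. Its Dirichlet quotient is $\Lambda=\Lambda(V_t)$, so the second inequality in (iii) follows from the energy identity. With $\widehat\br=\br/\n{\br}$ and $\mathbf y=(-\Delta-\Lambda)\widehat\br$,
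\[
\tfrac12\Lambda'=-\kappa\n{\mathbf y}^2+\ip{\Delta\widehat\br}{\mathbf u\cdot\nabla\widehat\br}+\ip{\mathbf y}{B\widehat\br}\le C\n{\nabla u}_{L_\infty}\Lambda+\frac{\n{B}^2}{4\kappa}.
\]
Splitting the Fourier series at the frequency $e+\n{w}_2$ gives, for any $\eta>0$,
\[
\n{\nabla u}_{L_\infty}\le C+C\n{w}_1\ln^{1/2}(e+\n{w}_2)\le\eta\n{w}_1^2+C_\eta\ln(e+\n{w}_2).
\]
So $\exp\bigl(C\int_0^T\n{\nabla u}_{L_\infty}\bigr)$ has all moments, and Gronwall's lemma yields the first inequality in (iii). The same pathwise bounds show that a nonzero solution cannot reach $0$. They also apply to the adjoint equation, which proves (ii). Finally, (iv) follows from~\eqref{eq-NS}, \ref{N3} and the H\"older continuity of $QW$.
\end{proof}

\subsection{Oseledets decomposition}
By Lemma~\ref{lm-apriori}, the multiplicative ergodic theorem for compact injective operators applies. We state the parts that we need; see~\cite{Rue} and Lian and Lu~\cite{LiLu}.

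\begin{teor}\label{thm-oseledets}
There are numbers $\lambda_1\ge\lambda_2\ge\cdots$ in $[-\infty,\infty)$, tending to $-\infty$, such that $\PP$-a.e.
\[
\lim_{t\to\infty}\frac1t\ln\n{{\textstyle\bigwedge^k}U_\w(t)}=\lambda_1+\dots+\lambda_k\quad\text{ for every }k.
\]
Whenever $\lambda_k>\lambda_{k+1}$, there is a measurable decomposition $H=E_k(\w)\oplus F_k(\w)$, with $\dim E_k=k$ and tempered projections, which has the following properties $\PP$-a.e.
\begin{itemize}
\item[\rm(i)] $U_\w(t)E_k(\w)=E_k(\theta_t\w)$ and $U_\w(t)F_k(\w)\subset F_k(\theta_t\w)$ for $t\geq0$.
\item[\rm(ii)] The singular values of $U_\w(t)|_{E_k(\w)}$ have exponential growth rates $\lambda_1,\dots,\lambda_k$, and the norm of $U_\w(t)|_{F_k(\w)}$ has growth rate $\lambda_{k+1}$.
\item[\rm(iii)] The spaces $E_k$ increase with $k$ and are measurable functions of the past. The spaces $F_k$ decrease with $k$ and are measurable functions of the future.
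\end{itemize}
\end{teor}
Part (iii) reflects the description of $F_k$ by the growth of forward orbits, and of $E_k$ by that of backward orbits.

\begin{defi}
The semiflow admits a \emph{generalized exponential separation of order $k$} if $\lambda_k>\lambda_{k+1}$.
\end{defi}

\section{Finiteness of the exponents as a consequence of sensitivity to the noise}\label{sec-finite}
In this section $w_0$ has law $\mu$. We consider solutions $\rho^1_t,\dots,\rho^k_t$ of~\eqref{eq-linear} with linearly independent initial values, and we assume that $(w_0,\rho_0^1,\dots,\rho_0^k)$ is independent of the noise after time $0$. Put $\br_t=\rho^1_t\wedge\dots\wedge\rho^k_t$. Let $V_t$ be the span of the $k$ solutions and $V'_t$ the span of the first $k-1$. By the Gram--Schmidt process we may take the initial values orthonormal, so that $\n{\br_0}=1$. An integer $T\ge4$ is fixed.

\begin{lema}\label{lm-noise}
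Let $\beta=1/(48\alpha+160)$. Almost surely,
\begin{equation}\label{eq-noise}
\n{U(2,T)\,L_v\br_2}\le e^X\,\n{v}_7\,\n{\br_T}^\beta\quad\text{ for all }v\in H^7.
\end{equation}
\end{lema}
\begin{proof}
For a force $f\in L_2([0,T],H^4)$ let $y$ solve $\partial_ty=\nu\Delta y+L^1_{w_t}y+f$ with $y_0=0$, and put
\[
\cJ f:=\int_0^TU(t,T)\,L_{y_t}\br_t\,dt.
\]
Lemma~\ref{lm-apriori}(i), applied to both equations, gives $\n{y_t}_4\le X\n{f}_{L_2H^4}$ and $\n{\rho^i_t}_1\le Xt^{-1/2}$. Hence $\n{\cJ f}\le X\n{f}_{L_2H^4}$.
\par\smallskip
Let $h$ be a deterministic unit vector of $L_2([0,T],H)$. Write $W=\xi\int_0^{\,\cdot}h+W'$, where $\xi$ is a standard Gaussian variable independent of $W'$, and regard $Z=\br_T$ as a function of $\xi$. Then $Z'=\cJ Qh$. The second derivative of $w$ solves the linearized equation with force $-2\{\Delta^{-1}y,y\}$, so it is bounded by $X$ in $H^3$. A second use of Duhamel's formula gives $\n{Z}+\n{Z'}+\n{Z''}\le X$, with $X$ independent of $h$.
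\par
We now use a Gaussian form of the integration by parts of Lions and Villani~\cite{LiVi}. For $\varepsilon>0$, the function $F=\ip{Z}{Z'}\,(\n{Z}^2+\varepsilon)^{-1/4}$ satisfies
\[
|F|\le\n{Z}^{1/2}\n{Z'},\qquad F'\ge\frac{\n{Z'}^2}{2(\n{Z}^2+\varepsilon)^{1/4}}-\n{Z}^{1/2}\n{Z''}.
\]
From $\EE F'=\EE(\xi F)$ we obtain, as $\varepsilon\to0$,
\begin{equation}\label{eq-ibp}
\EE\bigl(\n{\cJ Qh}^2\,\n{\br_T}^{-1/2}\bigr)\le C.
\end{equation}
Let $(h_i)_{i\ge1}$ be the real space-time trigonometric basis of $L_2([1,3],H)$, extended by zero and listed by increasing frequency. By~\eqref{eq-ibp}, the variable
\[
Y^2:=\n{\br_T}^{-1/2}\sum_{i\ge1}i^{-2}\,\n{\cJ Qh_i}^2
\]
has bounded expectation, so $1+Y\le e^X$. The $h_i$ of frequency at most $N$ have indices $i\le CN^3$. If $f_N$ is the projection of $f$ onto their span, then \ref{A} and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq-low}
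\n{\cJ f_N}\le CN^{\alpha+3}\,Y\,\n{\br_T}^{1/4}\,\n{f}_{L_2H}.
\end{equation}
This holds pathwise for all $f$ at once, so $f$ may now depend on the path.
\par\smallskip
Let $\n{v}_7=1$ and $0<\tau\le1$. Take a smooth probability density $\eta$ supported in $(-1,1)$, put $\eta_\tau(t)=\tau^{-1}\eta((t-2)/\tau)$, and choose
\[
f=\eta_\tau'\,v-\eta_\tau\,(\nu\Delta v+L^1_{w_t}v),\quad\text{ so that }\quad y_t=\eta_\tau(t)\,v.
\]
On $[1,3]$ we have $\n{\rho^i_t}_3\le X$, so the map $t\mapsto U(t,T)L_v\br_t$ has Lipschitz constant at most $X$. Thus $\n{\cJ f-U(2,T)L_v\br_2}\le X\tau$. By Lemma~\ref{lm-apriori}(iv), the norm of $f$ in $C^{1/3}([1,3],H^5)$ is at most $X\tau^{-3}$. As $f$ vanishes near the endpoints, it follows that $\n{f-f_N}_{L_2H^4}\le X\tau^{-3}N^{-1/3}$. Together with~\eqref{eq-low}, this yields
\[
\n{U(2,T)L_v\br_2}\le X\bigl(\tau+\tau^{-3}N^{-1/3}+\tau^{-3}N^{\alpha+3}\,Y\,\n{\br_T}^{1/4}\bigr).
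\]
If $\n{\br_T}\le1$, the choice $\tau=\n{\br_T}^\beta$, $N=\tau^{-12}$ gives~\eqref{eq-noise}. Otherwise \eqref{eq-noise} is immediate from Lemma~\ref{lm-apriori}(i).
\end{proof}

We will test~\eqref{eq-noise} against solutions of the adjoint equation. The next lemma, a duality argument familiar from control theory, provides enough of them.

\begin{lema}\label{lm-approx}
Let $N\ge1$ and $0<\varepsilon\le1$, and let $f\in H$ have frequencies at most $N$ and $\n{f}\le1$. Then there is $\phi\in H$ with
\[
\n{U(2,T)^*\phi-f}_6\le\varepsilon,\qquad\n{\phi}\le\exp\bigl(X(N/\varepsilon)^C\bigr),
\]
where $X$ and $C$ do not depend on $N$, $\varepsilon$ or $f$.
\end{lema}
\begin{proof}
For $0<\delta\le1$, $\rho\in H^1$ and $t\in[2,3]$ we have
\[
|\ip{f}{\rho}|\le\n{\rho}\le\delta\n{\rho}_1+e^{X/\delta^2}\n{U(t,T)\rho}.
\]
Indeed, if $\n{\rho}>\delta\n{\rho}_1$, then the Dirichlet quotient of $\rho$ is below $\delta^{-2}$ and Lemma~\ref{lm-apriori}(iii) applies. By the Hahn--Banach theorem, $f=U(t,T)^*\phi+g$ with $\n{\phi}\le e^{X/\delta^2}$ and $\n{g}_{-1}\le\delta$. Take $t=2+\tau$ and apply $U(2,t)^*$. Since $\frac{d}{dt}U(2,t)^*f=U(2,t)^*(\kappa\Delta+L_{w_t}^*)f$, Lemma~\ref{lm-apriori}(i) gives
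\[
\n{U(2,T)^*\phi-f}_6\le\n{U(2,t)^*f-f}_6+\n{U(2,t)^*g}_6\le X\tau N^8+X\tau^{-7/2}\delta.
\]
It remains to choose $\tau=\varepsilon/(2XN^8)$ and $\delta=\varepsilon\tau^{7/2}/(2X)$.
\end{proof}

Integration by parts shows that $\ip{\psi}{L_{\Delta f}\rho}=\ip{f}{\Gamma_\psi\rho}$, where
\[
\Gamma_\psi\rho:=\{\psi,\rho\}-\chi\,\Delta\{\psi,\Delta^{-1}\rho\}.
\]
For an integer $N\ge1$ let $\mathcal T_N$ consist of the four functions $\cos Nx_1$, $\sin Nx_1$, $\cos N(x_1+x_2)$ and $\sin N(x_1+x_2)$.

\begin{lema}\label{lm-gamma}
For $r=0,1$ we have $\n{\Gamma_\psi\rho}_r\le C\n{\psi}_6\n{\rho}_{r+1-\chi}$. Moreover, there is $c_0>0$, independent of $N$, with the following property. If $\n{\psi_f-f}_6\le c_0$ for each $f\in\mathcal T_N$, then
\[
\sum_{f\in\mathcal T_N}\n{\Gamma_{\psi_f}\rho}\ge c_0\n{\rho}\quad\text{ for all }\rho\in H^1.
\]
\end{lema}
\begin{proof}
Since $H^6\subset C^4$, the upper bound is clear for $\chi=0$. For $\chi=1$ it follows from
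\[
\Gamma_\psi\rho=-\{\Delta\psi,\Delta^{-1}\rho\}-2\sum_{i=1}^2\{\partial_i\psi,\partial_i\Delta^{-1}\rho\}.
\]
The operator $\Gamma_{e_a}$ sends $e_j$ to a multiple of $e_{j+a}$. The modulus of the coefficient is $|a\times j|$ if $\chi=0$, and $|a\times j|\,\bigl|2a\cdot j+|a|^2\bigr|\,|j|^{-2}$ if $\chi=1$. We add the squares of these moduli over $a=\pm(N,0)$ and $a=\pm(N,N)$. In the two cases the sum is at least
\[
j_2^2+(j_1-j_2)^2\ge\tfrac13|j|^2\qquad\text{and}\qquad|j|^{-4}\bigl(j_1^2j_2^2+(j_1^2-j_2^2)^2\bigr)\ge\tfrac14,
\]
respectively. Hence $\sum_f\n{\Gamma_f\rho}\ge c\n{\rho}_{1-\chi}$. By the upper bound with $r=0$, this inequality survives small perturbations of the functions $f$ in $H^6$.
\end{proof}

\begin{prop}\label{prop-holder}
Let $K=10/\beta$, which does not depend on $T$. Almost surely,
\begin{equation}\label{eq-holder}
\n{\br_2}\le\exp\bigl(X\Lambda(V_2')^C\bigr)\,\n{\br_T}^{1/K}.
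\end{equation}
\end{prop}
\begin{proof}
The argument is pathwise. Put $\Lambda=\Lambda(V_2')$, and let $g^1,\dots,g^{k-1}$ be an orthonormal basis of $V_2'$ (empty if $k=1$). Call $\psi$ \emph{admissible} if $\psi=U(2,T)^*\phi$ with $\n{\phi}\le\exp(X\Lambda^C)$.
\par\smallskip
The truncation of $g^i$ to the frequencies at most $8k\Lambda^{1/2}$ is within $1/(8k)$ of $g^i$ in $H$. We apply Lemma~\ref{lm-approx} to these truncations with $\varepsilon=1/(8k)$. The matrix of scalar products of the resulting functions with the $g^j$ is within $1/4$ of the identity. Inverting it, we obtain admissible $\psi^1,\dots,\psi^{k-1}$ with
\[
\ip{\psi^i}{g^j}=\delta_{ij},\qquad\n{\psi^i}\le C,\qquad\n{\psi^i}_6\le C\Lambda^3.
\]
Next let $N=\lceil C_1\Lambda^4\rceil$. For $f\in\mathcal T_N$ choose an admissible $\widetilde\psi_f$ with $\n{\widetilde\psi_f-f}_6\le1/N$, and put
\[
\psi_f:=\widetilde\psi_f-\sum_{i<k}\ip{\widetilde\psi_f}{g^i}\,\psi^i.
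\]
Then $\psi_f$ is admissible and orthogonal to $V_2'$. Since $|\ip{f}{g^i}|\le\Lambda^{1/2}/N$, we have $\n{\psi_f-f}_6\le C\Lambda^{7/2}/N\le c_0$ when the constant $C_1$ is large.
\par\smallskip
Write $\br_2=g^1\wedge\dots\wedge g^{k-1}\wedge\rho$, where $\rho$ is chosen orthogonal to $\psi^1,\dots,\psi^{k-1}$. Then $\n{\br_2}$ is the distance from $\rho$ to $V_2'$, so $\n{\br_2}\le\n{\rho}$. For every $\psi\in H$,
\begin{equation}\label{eq-contract}
\ip{\psi^1\wedge\dots\wedge\psi^{k-1}\wedge\psi}{\br_2}=\ip{\psi}{\rho}.
\end{equation}
Expanding this determinant shows that $\rho$ is a linear combination of $\rho^1_2,\dots,\rho^k_2$ with coefficients bounded by $X$. In particular $\n{\rho}_2\le X$.
\par\smallskip
Let $\psi$ be one of the $\psi_f$. The matrix of scalar products between $\psi^1,\dots,\psi^{k-1},\psi$ and $g^1,\dots,g^{k-1},\rho$ is diagonal, and so
\begin{equation}\label{eq-diag}
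\ip{\psi^1\wedge\dots\wedge\psi^{k-1}\wedge\psi}{L_v\br_2}=\ip{\psi}{L_v\rho}+\ip{\psi}{\rho}\sum_{i<k}\ip{\psi^i}{L_vg^i}.
\end{equation}
By admissibility and Lemma~\ref{lm-noise}, the modulus of the left side of~\eqref{eq-diag} is at most $\exp(X\Lambda^C)\n{v}_7\n{\br_T}^\beta$. By admissibility and~\eqref{eq-contract}, $|\ip{\psi}{\rho}|\le\exp(X\Lambda^C)\n{\br_T}$. Further, $|\ip{\psi^i}{L_vg^i}|\le C\Lambda^{1/2}\n{v}_7$ and $\n{\br_T}\le X$. Taking the supremum over $\n{v}_7\le1$, we conclude that
\[
\n{\Gamma_\psi\rho}_{-9}\le\exp(X\Lambda^C)\,\n{\br_T}^\beta.
\]
On the other hand, $\n{\Gamma_\psi\rho}_1\le X\Lambda^C$ by Lemma~\ref{lm-gamma}. The interpolation inequality $\n{\cdot}\le\n{\cdot}_{-9}^{1/10}\n{\cdot}_1^{9/10}$ and the lower bound of Lemma~\ref{lm-gamma} now give~\eqref{eq-holder}.
\end{proof}

\begin{teor}\label{thm-finite}
All the exponents $\lambda_k$ are finite. Moreover, for every $w_0\in\cX$ and $V\in\Gr_k$, the sequence $\bigl(w_n,\Lambda(U(0,n)V)\bigr)_{n\ge1}$ is tight in $\cX\times\R$ under $\PP_{w_0}$.
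\end{teor}
\begin{proof}
We first keep the stationary setting of this section. Call a sequence $(Y_n)$ of finite nonnegative random variables \emph{tame} if there is a nonnegative sequence $(Y_n')$, bounded in $L_p$ for each finite $p$, such that almost surely $Y_n\le Y_n'$ for all large $n$. Sums and products of tame sequences are tame, and so is $\sum_{m\le n}\gamma^{n-m}Y_m$ for $0<\gamma<1$. A tame sequence is tight. By Fatou's lemma, its Ces\`aro means have an almost surely finite lower limit.
\par\smallskip
We prove by induction on $k$ that $\Lambda(V_n)$, $n\ge1$, and $a_n:=\ln^+(\n{\br_n}/\n{\br_{n+1}})$ are tame. The sequence $\Lambda(V_n')$ is constant if $k=1$, and is tame by the induction hypothesis otherwise. Fix $T\ge6K+3$ and apply Proposition~\ref{prop-holder} from the initial time $n$. The positive parts of $\ln(\n{\br_{n+1}}/\n{\br_n})$ are tame by Lemma~\ref{lm-apriori}(i). Hence there is a tame sequence $(Y_n)$ with
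\[
a_n+a_{n+1}+\dots+a_{n+T-1}\le K(a_n+a_{n+1})+Y_n\quad\text{ for all }n\ge0.
\]
Let $\gamma=2^{-1/T}$ and $N\ge T$. Multiplying by $\gamma^{N-n}$ and adding over $0\le n\le N$, we get
\[
\frac{T-1}2\sum_{m=T-1}^{N+1}\gamma^{N+1-m}a_m\le3K\sum_{m=0}^{N+1}\gamma^{N+1-m}a_m+\sum_{n=0}^N\gamma^{N-n}Y_n.
\]
Since $(T-1)/2\ge3K+1$, it follows that
\[
a_{N+1}\le3K\gamma^{N+1-T}\sum_{m=0}^{T-2}a_m+\sum_{n=0}^N\gamma^{N-n}Y_n.
\]
Thus $(a_n)$ is tame. By Lemma~\ref{lm-apriori}(iii), $\Lambda(V_{n+1})\le X_n(1+a_n)$ with $(X_n)$ bounded in every $L_p$, which completes the induction. In particular,
\[
\lambda_1+\dots+\lambda_k\ge\limsup_{n\to\infty}\frac{\ln\n{\br_n}}n\ge-\liminf_{n\to\infty}\frac1n\sum_{m<n}a_m>-\infty.
\]
Finally, let $w_0$ and $V$ be deterministic. By~\eqref{eq-ac}, the law of $(w_1,U(0,1)V)$ is absolutely continuous with respect to a law whose first marginal is $\mu$. The same is then true of the laws of the whole processes, and tightness is preserved by an absolutely continuous change of probability.
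\end{proof}

\section{An algebraic substitute for the focusing condition}\label{sec-focus}
Let $\cS$ be the semigroup generated by the operators $\exp(\kappa\Delta+L_v)$, where $v$ is a real trigonometric polynomial of mean zero. Its elements are the solution operators of~\eqref{eq-linear} along paths which are constant on each interval $[n,n+1)$. A set of real $m\times m$ matrices is \emph{Zariski dense} if no nonzero polynomial vanishes on it.

\begin{prop}\label{prop-zariski}
Let $R\colon\R^m\to H$ be injective and $\Psi\colon H\to\R^m$ be onto, both linear and bounded. Then $\{\Psi GR:G\in\cS\}$ is Zariski dense.
\end{prop}
\begin{proof}
Replacing $R$ by $e^{\kappa\Delta}R$, we may assume that its range consists of smooth functions. We complexify $H$. Let $\mathcal P$ be the algebra of those functions of a bounded operator $G$ which are complex polynomials in finitely many coefficients $\int\psi\,G\rho$, with $\psi\in H$ and $\rho$ smooth. Let $\cI$ consist of the $P\in\mathcal P$ vanishing on $\cS$. It suffices to prove that $\cI=\{0\}$, because every matrix equals $\Psi GR$ for some bounded $G$.
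\par
Denote by $dP(G)[G']$ the derivative of $P$ at $G$ in the direction $G'$. If $L$ is a linear operator on the smooth functions, then $(\partial_LP)(G):=dP(G)[GL]$ defines a derivation of $\mathcal P$, and $[\partial_L,\partial_{L'}]=\partial_{[L,L']}$. Hence
\[
\mathfrak g:=\{L:\partial_L\cI\subset\cI\}
\]
is a complex Lie algebra.
\par\smallskip
\emph{Step 1: diagonal operators.} For complex $|z|\le1$ define $D_ze_j=z^{|j|^2}e_j$. Let $P\in\cI$ and $G\in\cS\cup\{\mathrm{Id}\}$. The function $z\mapsto P(GD_z)$ is holomorphic in the open unit disc and continuous on the closed one. It vanishes at the points $e^{-\kappa n}$, $n\ge1$, hence everywhere. So $P(\mathrm{Id})=0$, and $\cI$ is invariant under multiplication of the argument on the right by $D_z$, as it is by the elements of $\cS$.
\par\smallskip
\emph{Step 2: restriction to lines.} For $a\in\Z^2_*$ and $\ell\in\Z$, let $L_{a,\ell}$ agree with $L_{e_a}$ on the $e_j$ with $a\cdot j=\ell$, and vanish on the other $e_j$. We claim that $L_{a,\ell}\in\mathfrak g$. For $P\in\cI$, $G\in\cS$, $|\zeta|=1$ and $|z|\le1$, Step~1 gives
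\[
P\bigl(GD_\zeta\exp(\kappa\Delta+tL_v)D_{\bar\zeta}D_z\bigr)=0\quad\text{ for all }t\in\R.
\]
We differentiate at $t=0$. The result is linear in $v$, so it is also valid for $v=e_a$. By Duhamel's formula, the derivative of the exponential in that direction is
\[
\sum_{\ell\in\Z}b_\ell\,L_{a,\ell}\,e^{\kappa\Delta},\qquad b_\ell=\int_0^1e^{-r\kappa(2\ell+|a|^2)}\,dr>0.
\]
Since $D_\zeta L_{a,\ell}D_{\bar\zeta}=\zeta^{2\ell+|a|^2}L_{a,\ell}$, taking Fourier coefficients in $\zeta$ yields
\[
dP(GD_{z'})[GL_{a,\ell}D_{z'}]=0\quad\text{ for }|z'|\le e^{-\kappa}.
\]
The left side is holomorphic for $|z'|<1$ and continuous for $|z'|\le1$. So it vanishes at $z'=1$, as claimed.
\par\smallskip
\emph{Step 3: elementary matrices.} Let $i\ne j$ belong to $\Z^2_*$, and let $E_{ij}$ send $e_j$ to $e_i$ and the other basis vectors to $0$. With $p=i-j$, $\sigma\in\{2,3\}$ and a large integer $N$, put
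\[
a=\sigma p+Np^\perp,\qquad b=p-a,\qquad\ell=a\cdot j,\qquad\ell'=b\cdot(j+a).
\]
The vectors $a$ and $b$ are linearly independent, so~\eqref{eq-fourier} gives
\[
L_{b,\ell'}L_{a,\ell}=c(a,j)\,c(b,i-b)\,E_{ij}.
\]
Both $a\times j$ and $b\times i$ are nonzero affine functions of $N$. The same holds for
\[
|i-b|^2-|b|^2=|i|^2+2(\sigma-1)\,i\cdot p+2N\,i\cdot p^\perp
\]
for at least one value of $\sigma$, which we fix. As $|a|>|j|$ for large $N$, the coefficient of $E_{ij}$ is nonzero for large $N$.
\par
The reverse product $L_{a,\ell}L_{b,\ell'}$ can be nonzero on $e_{j+y}$ only if $b\cdot y=a\cdot b$ and $a\cdot y=-a\cdot b$. These equations imply $p\cdot y=0$ and
\[
N\,p^\perp\cdot y=|p|^2\bigl(N^2+\sigma(\sigma-1)\bigr).
\]
For $y\in\Z^2$ this forces $N$ to divide $\sigma(\sigma-1)|p|^2$, which is impossible when $N>6|p|^2$. So the commutator $[L_{b,\ell'},L_{a,\ell}]$ is a nonzero multiple of $E_{ij}$, and $E_{ij}\in\mathfrak g$.
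\par\smallskip
\emph{Step 4: conclusion.} Since $E_{ij}^2=0$, we have the finite expansion
\[
P\bigl(G(\mathrm{Id}+tE_{ij})\bigr)=\sum_{n\ge0}\frac{t^n}{n!}\,(\partial_{E_{ij}}^nP)(G).
\]
Therefore $\cI$ is invariant under right multiplication by $\mathrm{Id}+tE_{ij}$ for complex $t$. As $P(\mathrm{Id})=0$, each $P\in\cI$ vanishes on the group generated by these operators. This group consists of the matrices of determinant one on finitely many modes, extended by the identity.
\par
Let $B$ be any matrix on a finite set of modes $J$, and let $J'$ be a disjoint set of the same size. The matrix $\left(\begin{smallmatrix}B&-I\\I&0\end{smallmatrix}\right)$ on $J\cup J'$ has determinant one. When $J'$ moves to infinity, its extension converges in the weak operator topology to $B\oplus\mathrm{Id}$. So $P(B\oplus\mathrm{Id})=0$. Every bounded operator is a strong limit of operators of this form, and hence $P=0$.
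\end{proof}

Next we transfer this result to the random operators $U_\w(n)$. Let $\Psi(\w)\colon H\to\R^m$ be bounded, linear and onto, and let $\Phi(\w,M)\in[0,1]$ be continuous in the $m\times m$ matrix $M$. Assume that both are Borel functions of the future of $\w$. For $w_0\in\cX$, $R\in\mathcal L(\R^m,H)$ and $n\ge0$ define
\begin{equation}\label{eq-fn}
f_n(w_0,R):=\EE_{w_0}\,\Phi\bigl(\theta_n\w,\Psi(\theta_n\w)\,U_\w(n)R\bigr).
\end{equation}
The Markov property gives $f_{n+n'}(w_0,R)=\EE_{w_0}f_{n'}(w_n,U_\w(n)R)$.

\begin{lema}\label{lm-cont}
The function $f_1$ is continuous.
\end{lema}
\begin{proof}
The function $f_0$ is measurable in its first argument and continuous in the second. Fix $(w_0,R)$ and $\varepsilon>0$. By the Scorza Dragoni theorem, there is a closed set $K\subset\cX$ with $\PP_{w_0}(w_1\notin K)<\varepsilon$ such that $f_0$ is continuous on $K\times\mathcal L(\R^m,H)$. (To see this, apply Lusin's theorem to the upper and lower $N$-Lipschitz envelopes of $f_0$ in the second argument, for all integers $N$, at the points of a countable dense set.) Let $\widetilde f$ be a continuous extension of this restriction, with values in $[0,1]$.
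\par
Let $(w_0^i,R^i)\to(w_0,R)$. By~\ref{N1}, the expectations of $\widetilde f(w_1,U_\w(1)R^i)$ under $\PP_{w_0^i}$ converge to that of $\widetilde f(w_1,U_\w(1)R)$ under $\PP_{w_0}$. By~\ref{N2}, $\PP_{w_0^i}(w_1\notin K)<\varepsilon$ for large $i$. Hence $\limsup_i|f_1(w_0^i,R^i)-f_1(w_0,R)|\le2\varepsilon$.
\end{proof}

\begin{teor}\label{thm-generic}
Assume that, for $\PP$-a.e.\ $\w$, the zero set of $\Phi(\w,\cdot)$ is not Zariski dense. Then for every $w_0\in\cX$ and every injective $R$ there is $n\ge1$ with $f_n(w_0,R)>0$.
\end{teor}
\begin{proof}
Suppose not. Then $f_1(w_n,U_\w(n)R)=0$ holds $\PP_{w_0}$-a.s.\ for each $n\ge1$. By Lemma~\ref{lm-cont} and~\eqref{eq-support}, it holds along every continuous path from $w_0$. Let $G\in\cS$ and $w^*\in\cX$. The step function which produces $G$ is a bounded almost everywhere limit of continuous paths from $w_0$ to $w^*$. Therefore $f_1(w^*,GR)=0$. Integrating in $w^*$ with respect to $\mu$, we obtain
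\[
\Phi\bigl(\theta_1\w,\Psi(\theta_1\w)\,U_\w(1)\,GR\bigr)=0\quad\text{ for $\PP$-a.e.\ }\w.
\]
Since $\{GR:G\in\cS\}$ is separable, the null set can be chosen independently of $G$. The map $\Psi(\theta_1\w)U_\w(1)$ is onto, because $U_\w(1)$ has dense range. By Proposition~\ref{prop-zariski}, the zero set of $\Phi(\theta_1\w,\cdot)$ is then Zariski dense, a contradiction.
\end{proof}

\section{Exponential separation of every order from the Oseledets decomposition}\label{sec-simple}
We will use the following invariance principle, which is \cite[Theorem~1]{Le}; see also~\cite{AvVi}.

\begin{teor}\label{thm-ledrappier}
Let $\theta$ be an ergodic automorphism of a Lebesgue probability space. Let $\mathfrak B$ be a sub-$\sigma$-algebra such that $\theta^{-1}\mathfrak B\subset\mathfrak B$ and the $\theta^n\mathfrak B$ generate the whole $\sigma$-algebra. Let $B$ be a $\mathfrak B$-measurable map into $GL(l,\R)$ with $\ln^+\n{B^{\pm1}}$ integrable, and assume that all the Lyapunov exponents of the cocycle generated by $B$ are equal. Then every measurable family of probability measures $\pi_\w$ on the projective space of $\R^l$ with $B(\w)_*\pi_\w=\pi_{\theta\w}$ a.e.\ is $\mathfrak B$-measurable, up to a null set.
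\end{teor}

The next lemma is a form of an argument of Furstenberg~\cite{Fu}.

\begin{lema}\label{lm-furst}
Let $l\ge2$, and let $\pi,\pi'$ be probability measures on the projective space of $\R^l$. Then the set $\{g\in GL(l,\R):g_*\pi=\pi'\}$ is not Zariski dense.
\end{lema}
\begin{proof}
We may assume that the set contains some $g_0$. Suppose first that $\pi$ charges a proper subspace, and take one, $V$, of minimal dimension. Distinct subspaces of this dimension meet in $\pi'$-null sets, so only finitely many of them have $\pi'$-mass $\pi(V)$. Every $g$ in the set maps $V$ onto one of these, which is a nontrivial algebraic condition.
\par
Suppose now that no proper subspace is charged. If $(g_n)_*\pi=\pi$, $\n{g_n}=1$ and $g_n\to g$, then $\pi$ is carried by the range of $g$, so $g$ is invertible. Thus the stabilizer of $\pi$ is compact modulo scalars, and it preserves a scalar product up to a factor. This is again a nontrivial algebraic condition on $g_0^{-1}g$.
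\end{proof}

\begin{teor}\label{thm-main}
Assume \textup{\ref{A}}, and let $\nu>0$, $\kappa>0$ and $\chi\in\{0,1\}$. Then all the Lyapunov exponents of~\eqref{eq-linear} are finite and simple. That is, the semiflow admits a generalized exponential separation of every order.
\end{teor}
\begin{proof}
By Theorems~\ref{thm-oseledets} and~\ref{thm-finite}, each exponent is finite and has finite multiplicity. Suppose to the contrary that $\lambda=\lambda_{r+1}=\dots=\lambda_m$ has multiplicity $l=m-r\ge2$. If $r=0$, we put $E_0=\{0\}$ and $F_0=H$. We write $\theta=\theta_1$ and split $\R^m=\R^r\oplus\R^l$.
\par\smallskip
Choose an isometry $R(\w)$ from $\R^m$ onto $E_m(\w)$ which maps $\R^r$ onto $E_r(\w)$ and is a Borel function of the past. Choose an isometry from $\R^m$ onto $F_m(\w)^\perp$ which maps $\R^r$ onto $F_r(\w)^\perp$ and is a Borel function of the future, and let $\Psi(\w)\colon H\to\R^m$ be its adjoint. By invariance,
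\begin{equation}\label{eq-Apm}
U_\w(1)R(\w)=R(\theta\w)A^-(\w),\qquad\Psi(\theta\w)U_\w(1)=A^+(\w)\Psi(\w),
\end{equation}
where $A^-$ is block upper triangular and $A^+$ is block lower triangular. Because $E_m\oplus F_m=E_r\oplus F_r=H$, the matrix $\Psi(\w)R(\w)$ and its upper left block are invertible. The matrix $A^-$ is invertible, and by~\eqref{eq-Apm} so is $A^+$.
\par
For a block matrix $M$ with $\det M\,\det M_{11}\ne0$ consider the Schur complement
\[
\Sch M:=M_{22}-M_{21}M_{11}^{-1}M_{12}\in GL(l,\R),
\]
with the conventions $\det M_{11}=1$ and $\Sch M=M$ if $r=0$. Put $B^\pm=A^\pm_{22}$ and $g=\Sch(\Psi R)$. The triangular forms give $\Sch(A^+M)=B^+\Sch M$ and $\Sch(MA^-)=(\Sch M)B^-$. Denoting by $B_n^\pm$ the products along $n$ steps, we obtain
\begin{equation}\label{eq-conj}
\Sch\bigl(\Psi(\theta^n\w)U_\w(n)R(\w)\bigr)=g(\theta^n\w)\,B_n^-(\w)=B_n^+(\w)\,g(\w).
\end{equation}

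Now we examine the growth of volume. The matrices $B^-$ and $B^+$ represent the action of $U_\w(1)$ on $E_m/E_r$ and on $F_r/F_m$, with the quotient norms. In particular, $\ln^+\n{B^\pm}$ is integrable. The number $|\det B_n^-|$ is the ratio of the volume expansions on $E_m$ and on $E_r$. Hence Theorem~\ref{thm-oseledets}(ii) gives
\[
\lim_{n\to\infty}\frac1n\ln|\det B_n^-|=l\lambda\quad\PP\text{-a.e.}
\]
By~\eqref{eq-conj}, the same limit holds in probability for $B_n^+$. As $\lambda$ is finite, Birkhoff's theorem shows that $\ln|\det B^\pm|$ is integrable with mean $l\lambda$. The inequality $\n{B^{-1}}\le\n{B}^{l-1}/|\det B|$ then shows that $\ln^+\n{(B^\pm)^{-1}}$ is integrable. In both quotients every class has a representative in $F_r$, so no exponent of $B^\pm$ exceeds $\lambda$. Their sum is $l\lambda$, so they are all equal to $\lambda$.
\par\smallskip
Since the projective space is compact, there is a measurable family of probability measures with $B^-(\w)_*\pi^-_\w=\pi^-_{\theta\w}$; see Arnold~\cite[Section~1.5]{Ar}. By~\eqref{eq-conj}, the family $\pi^+_\w:=g(\w)_*\pi^-_\w$ has the same property for $B^+$. We apply Theorem~\ref{thm-ledrappier} twice. For $\theta$ and $B^+$, it shows that $\pi^+$ is a function of the future. For $\theta^{-1}$ and $B^-(\theta^{-1}\w)^{-1}$, it shows that $\pi^-$ is a function of the past. We take Borel versions of both. By~\eqref{eq-conj}, $\PP$-a.e.,
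\begin{equation}\label{eq-match}
\Sch\bigl(\Psi(\theta^n\w)U_\w(n)R(\w)\bigr)_*\pi^-_\w=\pi^+_{\theta^n\w}\quad\text{ for all }n\ge1.
\end{equation}

Fix a past for which~\eqref{eq-match} holds with conditional probability one. This fixes $w_0$, $R$ and $\pi^-$, and the conditional law of the future is $\PP_{w_0}$. Let $d\le1$ be a metric for the weak convergence of measures, and define
\[
\Phi(\w,M):=\min\{1,|\det M\,\det M_{11}|\}\;d\bigl((\Sch M)_*\pi^-,\pi^+_\w\bigr),
\]
with the value $0$ when $\det M\,\det M_{11}=0$. This function is continuous in $M$. As $\Sch$ is a rational map onto $GL(l,\R)$, Lemma~\ref{lm-furst} shows that the zero set of $\Phi(\w,\cdot)$ is not Zariski dense. But~\eqref{eq-match} says that $f_n(w_0,R)=0$ for all $n\ge1$. This contradicts Theorem~\ref{thm-generic}.
\end{proof}

\section{Projective processes and strange eigenmodes}\label{sec-conseq}
The decompositions $H=E_k(\w)\oplus F_k(\w)$ are now defined for every $k$. We first check that a prescribed initial subspace almost surely avoids the slow space. By~\eqref{eq-ac}, $F_k(\theta_1\w)$ is defined $\PP_{w_0}$-a.s.\ for every $w_0\in\cX$.

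\begin{prop}\label{prop-trans}
For every $w_0\in\cX$ and $V\in\Gr_k$,
\[
U_\w(1)V\oplus F_k(\theta_1\w)=H\quad\PP_{w_0}\text{-a.s.}
\]
\end{prop}
\begin{proof}
Let $\Psi(\w)\colon H\to\R^k$ be a Borel function of the future with kernel $F_k(\w)$, and take $\Phi(M)=\min\{1,|\det M|\}$ in~\eqref{eq-fn}. Let $R_n$ be an isometry from $\R^k$ onto $U_\w(n)V$. As in~\eqref{eq-Apm}, $\Psi(\theta_1\w)U_\w(1)$ and $\Psi(\w)$ differ $\PP$-a.e.\ by an invertible matrix. Hence, by~\eqref{eq-ac}, the events
\[
\mathcal A_n:=\bigl\{\det\bigl(\Psi(\theta_n\w)U_\w(n)R_0\bigr)=0\bigr\},\qquad n\ge1,
\]
coincide $\PP_{w_0}$-a.s. Suppose that they have positive probability. By the Markov property,
\[
f_1(w_n,R_n)\le1-\PP_{w_0}\bigl(\mathcal A_1\mid w_t,\ 0\le t\le n\bigr),
\]
and by L\'evy's theorem the right side tends to $0$ almost surely on $\mathcal A_1$. By Theorem~\ref{thm-finite}, with probability as close to one as we wish, $(w_n,R_n)$ visits a fixed compact set infinitely often. So there is a limit point $(w^*,R^*)$, with $R^*$ an isometry, at which the continuous function $f_1$ vanishes. For these initial data $\mathcal A_1$, and therefore every $\mathcal A_n$, has probability one. Thus $f_n(w^*,R^*)=0$ for all $n\ge1$, contrary to Theorem~\ref{thm-generic}.
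\end{proof}

\begin{teor}\label{thm-grass}
Under the assumptions of \textup{Theorem~\ref{thm-main}}, the following assertions hold for every $k\ge1$.
\begin{itemize}
\item[\rm(i)] For every $w_0\in\cX$ and all linearly independent $\rho^1,\dots,\rho^k\in H$,
\[
\lim_{t\to\infty}\frac1t\ln\n{U_\w(t)\rho^1\wedge\dots\wedge U_\w(t)\rho^k}=\lambda_1+\dots+\lambda_k\quad\PP_{w_0}\text{-a.s.}
\]
\item[\rm(ii)] For every $w_0\in\cX$ and all $V,V'\in\Gr_k$,
\[
\limsup_{t\to\infty}\frac1t\ln\dist\bigl(U_\w(t)V,U_\w(t)V'\bigr)\le\lambda_{k+1}-\lambda_k<0\quad\PP_{w_0}\text{-a.s.}
\]
\item[\rm(iii)] The Markov process $(w_t,U_\w(t)V)$ on $\cX\times\Gr_k$ has exactly one stationary probability measure, namely the law of $(\w(0),E_k(\w))$ under $\PP$.
\end{itemize}
\end{teor}
\begin{proof}
Let $\w$ satisfy the conclusions of Theorem~\ref{thm-oseledets}. A complement $V$ of $F_k(\w)$ is the graph of a linear map from $E_k(\w)$ to $F_k(\w)$. Then $U_\w(t)V$ is the graph of a map from $E_k(\theta_t\w)$ to $F_k(\theta_t\w)$ whose norm is at most $\exp((\lambda_{k+1}-\lambda_k)t+o(t))$. Hence
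\begin{equation}\label{eq-attract}
\limsup_{t\to\infty}\frac1t\ln\dist\bigl(U_\w(t)V,E_k(\theta_t\w)\bigr)\le\lambda_{k+1}-\lambda_k,
\end{equation}
and the volume on $V$ grows at the same rate as on $E_k(\w)$. So, $\PP$-a.e., the limits in (i) and (ii) hold for all complements of $F_k(\w)$. This is a property of the future. By~\eqref{eq-ac} it holds $\PP_{w_0}$-a.s.\ from time $1$ on, and Proposition~\ref{prop-trans} gives (i) and (ii).
\par\smallskip
The measure in (iii) is stationary, because $E_k$ is invariant and depends only on the past. Any stationary measure $\pi$ has first marginal $\mu$. Sample $\w$ from $\PP$, and then $V$ from the conditional law $\pi(\,\cdot\mid\w(0))$. The pair $(\w(t),U_\w(t)V)$ has law $\pi$ for all $t\ge0$. By Proposition~\ref{prop-trans} and~\eqref{eq-attract}, its distance to $(\w(t),E_k(\theta_t\w))$ tends to $0$ almost surely. Hence the two laws coincide.
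\end{proof}

For $k=1$ and $\chi=0$ we obtain the strange eigenmode.

\begin{coro}\label{cor-strange}
Consider the passive scalar equation under assumption~\textup{\ref{A}}. There is a unit vector $\varphi(\w)\in H$, depending only on the past of the velocity, such that for every nonzero $\rho\in H$ and $\PP$-a.e.\ $\w$,
\[
\limsup_{t\to\infty}\frac1t\ln\min_{\pm}\Bigl\lVert\frac{U_\w(t)\rho}{\n{U_\w(t)\rho}}\pm\varphi(\theta_t\w)\Bigr\rVert\le\lambda_2-\lambda_1<0
\]
and
\[
\lim_{t\to\infty}\frac1t\ln\n{U_\w(t)\rho}=\lambda_1=-\kappa\,\EE\n{\varphi}_1^2>-\infty.
\]
\end{coro}
\begin{proof}
Let $\varphi(\w)$ be a measurably chosen unit vector of $E_1(\w)$. The two limits follow from Proposition~\ref{prop-trans}, \eqref{eq-attract} and Theorem~\ref{thm-grass}(i). The energy identity reads $\ln\n{U_\w(t)\varphi(\w)}=-\kappa\int_0^t\n{\varphi(\theta_r\w)}_1^2\,dr$, and Birkhoff's theorem gives the formula for $\lambda_1$.
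\end{proof}

\begin{nota}
The proofs give no explicit lower bound for the gaps $\lambda_k-\lambda_{k+1}$, and they do not recover the quantitative bound on $\lambda_1$ of~\cite{HPRY}. Nor do they decide the sign of $\lambda_1$ for the linearized equation. The lower bound on the $q_j$ is used in~\ref{N2}, \eqref{eq-support} and~\eqref{eq-low}, so forces acting on finitely many modes, as in Hairer and Mattingly~\cite{HaMa}, are not covered.
\end{nota}

\end{document}
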